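# Breathers beyond sine-Gordon

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct real, time-periodic, exponentially localized solutions of $u_{tt}-\Delta u+f(u)=0$ in every space dimension, with $f$ smooth. In dimensions one and three, $f$ can be real-analytic on all of $\mathbb R$. In particular, sine-Gordon is not the only real-analytic Klein–Gordon equation with a breather.

## 1. Introduction

Consider
$$u_{tt}-\Delta u+f(u)=0,\qquad x\in\mathbb R^d,\qquad f(0)=0<f'(0).\tag{1}$$
A *breather* is a smooth real solution that is periodic and non-constant in $t$ and, with its first derivatives, decays exponentially in $x$. For $d=1$ and $f=\sin$, there are the breathers $4\arctan\frac{\varepsilon\cos\omega t}{\omega\cosh\varepsilon x}$. Throughout, $\omega=\sqrt{1-\varepsilon^2}$.

The question whether any essentially different smooth or analytic $f$ has a breather goes back to the 1980s [2, 3]. The prevailing belief has been that no other analytic $f$ has one, and that none exist for $d\ge2$ [4, Ch. 1 and §2.3]. The reason is that infinitely many harmonics lie in the continuous spectrum, and each must fail to radiate.

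**Previous results.**

- Kichenassamy [5] characterized sine-Gordon by the convergence of the small-amplitude expansion on a certain domain.
- Birnir–McKean–Weinstein [6] and Denzler [7] showed that the sine-Gordon breather family does not survive nontrivial analytic perturbations.
- Mandel [8] proved uniqueness of the sine-Gordon breather, in all dimensions, within a quasimonochromatic ansatz.
- Following the formal work of Segur–Kruskal [9], Gomide–Guardia–Seara–Zeng [10] proved that generic odd analytic $f$ have no small single-bump breathers when $d=1$.
- Known existence results change the problem. They use $x$-dependent coefficients [11], non-decaying or weakly decaying tails [12, 13], or nonlinearities that are singular at $0$ [4, §2.3].

To my knowledge, no breather of (1) with smooth $f$ was known apart from those of sine-Gordon.

**New results.** Fix any $\ell\in\mathbb N$. Below, "small" means smaller in $C^\ell(\mathbb R)$ than any prescribed bound.

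**Theorem A.** *For every $d\ge1$ there is a small odd $g\in C_c^\infty(\mathbb R)$ such that (1) with $f(u)=u+g(u)$ has a radial breather. If $d\in\{1,3\}$, one can instead take $g$ small, odd and real-analytic on $\mathbb R$, with a real-analytic breather.*

The smooth $f$ constructed here is a polynomial near $0$, and the analytic one is unbounded. So neither is a rescaled sine.

**Theorem B.** *Let $d\le3$, and let $f_0$ be smooth and odd, with $f_0'(0)=1$ and $f_0'''(0)<0$.*

1. *There is a small odd $g\in C_c^\infty(\mathbb R)$, vanishing to infinite order at $0$, such that $f_0+g$ has a sequence of radial breathers with amplitudes tending to $0$.*
2. *Suppose $d\in\{1,3\}$ and $f_0$ is real-analytic on $\mathbb R$. For every sufficiently small $\varepsilon>0$ there is a small odd real-analytic $g$ such that $f_0+g$ has a real-analytic radial breather of frequency $\omega$.*

Thus, for smooth odd focusing $f$, no condition on the Taylor series can exclude small breathers. In the analytic statements $g$ is tuned to one frequency, so there is no conflict with [5–7, 10]. We do not treat entire $f$, or decide the question for a prescribed model such as $\phi^4$.

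**The idea.** Ndangali and Shabanov [1] obtain bound states in the continuum by making the radiation of two separated arrays interfere destructively in every open channel. With three or more open channels, they must also tune the material.

A breather has infinitely many open channels. Our emitters are the places where level sets of $u$ are tangent to light rays, and our material is $f$, which can be tuned level by level. Emitters whose signals are delayed by half a period cancel in all odd harmonics at once. (Cancellation of individual harmonics of oscillons is discussed in [14].) We make this exact using an Ingham-type moment argument, Nash–Moser iteration, and Abel inversion on adapted complex domains.

## 2. Setting

Let $N(\varepsilon,U)$ be smooth up to $\varepsilon=0$ and odd in $U$, with $\partial_UN(\varepsilon,0)=0$. Put
$$\bar N(q)=\frac1\pi\int_0^{2\pi}N(0,q\cos t)\cos t\,dt.$$
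We assume:

**(H)** The equation $-\Delta Q+Q+\bar N(Q)=0$ has a positive, radially decreasing solution tending to $0$, and $1-\Delta+\bar N'(Q)$ has no radial $L^2$ kernel.

ODE uniqueness then gives $Q'(r)<0$ for $r>0$ and $Q''(0)<0$. Also $Q$ and its derivatives are $O(e^{-cr})$ for every $c<1$. We use two cases.

- **Case A.** $N=-\frac43U^3+\frac15U^5$, cut off beyond $|U|=2Q(0)$, so that $\bar N=-q^3+q^5/8$ on the range of $Q$. For $d\ge2$, (H) follows by rescaling [15, Theorem 2], which gives a nondegenerate ground state of $-\Delta u=-u^5+u^3-\mu u$ for $0<\mu<3/16$. For $d=1$ it is elementary.
- **Case B.** $N=\varepsilon^{-3}(f_0(\varepsilon U)-\varepsilon U)$ and $d\le3$. Then $\bar N=f_0'''(0)q^3/8$, and (H) is the nondegeneracy of the cubic ground state [16].

We seek $U(y,t)$ near $U^0=Q(|y|)\cos t$, and an odd function $G$, such that
$$PU+N(\varepsilon,U)+G(U)=0,\qquad P=\varepsilon^{-2}(\omega^2\partial_t^2+1)-\Delta_y.\tag2$$
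Then $u=aU(\varepsilon x,\omega t)$ solves (1) with $f(u)=u+a\varepsilon^2(N+G)(u/a)$. We take $a=1$ in Case A and $a=\varepsilon$ in Case B.

**Spaces.** Let $w(y)^2$ be the average of $e^{\theta\cdot y}$ over unit vectors $\theta$. Set $\|V\|_k=\|wV\|_{H^k(\mathbb R^d\times\mathbb T)}$, where $\mathbb T=\mathbb R/2\pi\mathbb Z$. Let $X$ consist of the real functions
$$V=\sum_{n\ge1\text{ odd}}V_n(|y|)\cos nt$$
with all these norms finite. For integer $k$, radial symmetry makes $\|V\|_k$ equivalent to $\|e^{y_1/2}V\|_{H^k}$. So elements of $X$ are $O(e^{-|y|/2})$, with all derivatives.

Let $\Pi$ project onto $n=1$, where $P=1-\Delta$. For odd $n\ge3$, $P$ acts as $-\Delta-\lambda_n^2$, where
$$\lambda_n=\varepsilon^{-1}\sqrt{n^2\omega^2-1}\asymp n/\varepsilon,\qquad|\lambda_n-\lambda_{n'}|\ge\omega|n-n'|/\varepsilon.$$
The radiation of a source $F$ into channel $n$ is
$$M_nF=\int F\,e^{i(\lambda_ny_1+nt)}\,dy\,dt.$$

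**Conventions.** In §§2–4, constants $C,c$ are independent of $\varepsilon$. In an estimate of order $k$, the sign $\lesssim$ allows a factor $C_k\varepsilon^{-p_k}$. We use the standard interpolation inequalities and the tame estimates for products, compositions and implicit functions [17]. These bound high norms of the output linearly in high norms of the input, with a fixed loss of derivatives, when a fixed low norm is bounded.

We also use the following consequence of the Neumann series. If $\|Tv\|_0\le\frac12\|v\|_0$ and $\|Tv\|_k\le\frac12\|v\|_k+B\|v\|_0$, then
$$\|(I+T)^{-1}v\|_k\le2\|v\|_k+4B\|v\|_0.\tag3$$

**Lemma 1.** *Let $F\in X$.*

*(a) For real $k\ge0$, $\ \sum_n n^{2k}\lambda_n^{d-1}|M_nF|^2\le C\|F\|_k^2$.*

*(b) If all $M_nF$ vanish, there is $P^{-1}F\in X$ with $\|P^{-1}F\|_{k+1}\le C_k\|F\|_k$ for integers $k\ge0$. For any splitting $F=F^a+F^b$ in $X$,*
$$\|P^{-1}F-(1-\Delta)^{-1}\Pi F^a\|_0\le C\varepsilon\|F^a\|_0+C\|e^{y_1/2}F^b\|_{H^{-1}}.$$

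*Proof.* By radial symmetry, the Fourier transform of $e^{y_1/2}F_n$ at $\xi\in\mathbb R^d$ is $\phi_n(\zeta)$, where $\zeta^2=(\xi+ie_1/2)^2$ and $\phi_n$ is even and holomorphic in $|\operatorname{Im}\zeta|<1/2$. Also $M_nF=\pi\phi_n(\lambda_n)$.

For $d\ge2$, write $\zeta=p+iq$ with $p\ge0$. Then $\xi_1=2pq$ and $|\xi'|^2=(p^2+\frac14)(1-4q^2)$. So $d\xi$ pushes forward to a density comparable to $\lambda_n^{d-1}$ on the disc $|\zeta-\lambda_n|<1/4$. The mean value inequality gives (a). For $d=1$, use Cauchy's formula in the strip.

For (b), divide $\phi_n$ by $\zeta^2-\lambda_n^2$. The quotient is holomorphic, so Paley–Wiener applies. On the disc, division by $\zeta-\lambda_n$ is bounded in $L^2$ for holomorphic functions vanishing at the centre. Off the disc, $|\zeta^2-\lambda_n^2|\ge c(|\xi|+\lambda_n)$. Hence the quotient is bounded in $L^2(d\xi)$, with any polynomial weight, by the norm of $C\phi_n/(|\xi|+\lambda_n)$. Finally,
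$$(|\xi|+\lambda_n)^{-1}\le C\min\big(\varepsilon,(|\xi|+n)^{-1}\big),$$
and for $n=1$ we have $|1+\zeta^2|\ge\frac34+|\xi|^2$. ∎

## 3. Cancelling all channels

Fix a compact interval $J\subset(0,Q(0))$. Fix $m=m(d)$ large and $r_0>0$ small. In this section $\varepsilon$ is small and
$$U\in X,\qquad\|U-U^0\|_{C^m}<r_0,\qquad A_k:=1+\|U\|_{C^{k+m}}.\tag4$$

**Lemma 2.** *There is a linear map $h\mapsto\gamma_h$ from $X$ to smooth odd functions supported in $\pm J$ such that $M_n(\gamma_h\circ U)=M_nh$ for all odd $n\ge3$, and*
$$\|e^{y_1/2}\gamma_h\circ U\|_{H^{-1}}\le C\varepsilon^{1/2}\|h\|_0,\qquad\|\gamma_h\|_{H^k}+\|\gamma_h\circ U\|_k\lesssim\sum_{i+j=k}A_i\|h\|_{j+1/2}.$$

*Proof.* **Radiation of one level.** The coarea formula gives
$$\lambda_n^{d/2}M_n(\gamma\circ U)=\int_J\gamma\psi_n\,dc,\qquad\psi_n(c)=2\lambda_n^{d/2}\int_{U=c}e^{i\lambda_n(y_1+\sigma_nt)}\frac{dS}{|\nabla U|},$$
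where $\sigma_n=n/\lambda_n=O(\varepsilon)$. The level set is compact and lies in $|t|<\pi/2$.

On $\{U^0=c\}$, the function $y_1$ has exactly two critical points, $(\pm Q^{-1}(c)e_1,0)$. They are nondegenerate because $Q'<0$. Hence for small $\sigma$, the function $y_1+\sigma t$ has exactly two critical points on $\{U=c\}$, both nondegenerate. Their values are $\pm H(c,\sigma)$, with $|\partial_cH|$ bounded below.

Take a fixed finite partition of unity, with pieces paired by $(y,t)\mapsto-(y,t)$. Near the maximum, the Morse lemma gives coordinates $(c,\zeta)$ in which $U=c$ and the phase is $H-|\zeta|^2$. Away from the critical points, use coordinates in which $U=c$ and the phase is $H+\zeta_1$. These coordinates are built from implicit functions, Taylor's formula and a matrix square root, so they obey tame estimates.

After $e^{i\lambda_nH}$ is factored out, $c$-derivatives fall only on the amplitudes. Stationary phase therefore gives, with $H_n=H(\cdot,\sigma_n)$,
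$$\psi_n=\operatorname{Re}(a_ne^{i\lambda_nH_n}),\qquad|a_n|\ge C^{-1},\qquad\|a_n\|_{C^{k+6}}+\|H\|_{C^{k+6}}\le C_kA_k.$$

**Almost orthogonality.** Fix a nonzero real $\chi\in C_c^\infty(\operatorname{int}J)$, and put $\mathcal G_{nn'}=\int\chi^2\psi_n\psi_{n'}$. We have
$$|\lambda_{n'}(\sigma_n-\sigma_{n'})|=|(\lambda_{n'}-\lambda_n)\sigma_n+n-n'|\le C\varepsilon|\lambda_n-\lambda_{n'}|.$$
So $\lambda_nH_n\pm\lambda_{n'}H_{n'}$ equals $\lambda_n\pm\lambda_{n'}$ times a tamely bounded phase whose derivative is bounded away from zero. Integration by parts yields
$$C^{-1}\le\mathcal G_{nn}\le C,\qquad|\mathcal G_{nn'}|\le C_kA_k\Big(\frac{\varepsilon}{|n-n'|}\Big)^{k+3}\quad(n\ne n').\tag5$$
Write $|\beta|_k=\|(n^k\beta_n)\|_{\ell^2}$. The same argument and Schur's test give, for $b_n$ supported in $\operatorname{supp}\chi$,
$$\Big\|\sum\beta_nb_ne^{i\lambda_nH_n}\Big\|_{L^2}\le C|\beta|_0\sup_n\|b_n\|_{C^2}.\tag6$$

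By (5), $\mathcal G$ is uniformly invertible in $|\cdot|_0$ and in $|\cdot|_{-1}$. Using $n^k\le2n'^k+C_k|n-n'|^k$ and (3), we also get
$$|\mathcal G^{-1}\alpha|_k\le C|\alpha|_k+C_kA_k|\alpha|_0.$$

**The correction.** Put $\alpha_n=\lambda_n^{d/2}M_nh$ and $\beta=\mathcal G^{-1}\alpha$. Define $\gamma_h=\chi^2\sum\beta_n\psi_n$, extended oddly. This has the required moments. Lemma 1(a) gives
$$|\alpha|_k\le C\varepsilon^{-1/2}\|h\|_{k+1/2},\qquad|\alpha|_{-1}\le C\varepsilon^{-1/2}\|h\|_0.$$
Differentiating the series and using (6) gives $\|\gamma_h\|_{H^k}\lesssim\sum_{i+j=k}A_i|\beta|_j$. The chain rule, the coarea formula and $A_iA_j\le CA_{i+j}$ now give the second estimate.

For the first, write $e^{i\lambda_nH_n}=(i\lambda_nH_n')^{-1}\partial_ce^{i\lambda_nH_n}$. By (6), $\gamma_h=\Gamma'+\Gamma_1$, with both functions supported in $\pm J$ and
$$\|\Gamma\|_{L^2}+\|\Gamma_1\|_{L^2}\le C\varepsilon|\beta|_{-1}\le C\varepsilon^{1/2}\|h\|_0.$$
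Conclude using $\Gamma'\circ U=|\nabla U|^{-2}\nabla U\cdot\nabla(\Gamma\circ U)$. ∎

Let $W^0=\partial_UN(0,U^0)$.

**Proposition 3.** *Assume (4). Let $W$ be real, radial, even and $\pi$-periodic in $t$, with bounded derivatives and $\|W-W^0\|_\infty<r_0$. Put $B_k=A_k+\|W\|_{C^k}$. For each $h\in X$ there are $V\in X$ and a smooth odd $\gamma$ supported in $\pm J$ with*
$$(P+W)V+\gamma\circ U=h,\qquad\|V\|_k+\|\gamma\|_{H^k}\lesssim\|h\|_{k+1}+B_{k+1}\|h\|_0.$$

*Proof.* Put $Sh=P^{-1}(h-\gamma_h\circ U)$. Then
$$(P+W)Sh+\gamma_h\circ U=(I+WS)h.$$
Let $K=W^0(1-\Delta)^{-1}\Pi$, a compact operator. Since $\Pi W^0\Pi=\bar N'(Q)\Pi$, hypothesis (H) makes $I+K$ injective. So it is invertible in each norm $\|\cdot\|_k$. Lemmas 1 and 2 give
$$\|(WS-K)h\|_0\le C(\varepsilon^{1/2}+r_0)\|h\|_0,$$
$$\|(WS-K)h\|_k\lesssim B_k\|h\|_0+\sum_{i+j\le k-1}B_i\|h\|_{j+1/2}.$$
With $l=j+\frac12<k$, each term of the sum is at most $C(B_k\|h\|_0)^{1-l/k}\|h\|_k^{l/k}$. By Young's inequality, $T=(WS-K)(I+K)^{-1}$ satisfies the hypotheses of (3) with $B\lesssim B_k$. Take $V=S\tilde h$ and $\gamma=\gamma_{\tilde h}$, where $\tilde h=(I+K)^{-1}(I+T)^{-1}h$. ∎

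## 4. Smooth nonlinearities

Let $E=X\times H^\infty_{\rm odd}(\mathbb R)$, with the product norms. Smooth frequency cutoffs, conjugated by $w$ on $X$, give smoothing operators $\mathcal S_\theta$. For $j\le k$,
$$\|\mathcal S_\theta v\|_k\le C\theta^{k-j}\|v\|_j,\qquad\|v-\mathcal S_\theta v\|_j\le C\theta^{j-k}\|v\|_k.$$
We need Moser's iteration with polynomial control of the constants.

**Lemma 4.** *Let $\mathcal F$ map $\{z\in E:\|z\|_\mu\le1/\Theta\}$ into a space with norm $|\cdot|$. Suppose that on this ball*
$$|\mathcal F'(z)v|\le\Theta\|v\|_\mu,\qquad|\mathcal F(z+v)-\mathcal F(z)-\mathcal F'(z)v|\le\Theta\|v\|_\mu^2.$$
*Suppose also that $\mathcal F'(z)v=-\mathcal F(z)$ has a solution $v(z)$ with*
$$\|v(z)\|_0\le\Theta|\mathcal F(z)|,\qquad\|v(z)\|_k\le\Theta_k(1+\|z\|_{k+\mu})\quad\text{for all }k.$$
*Given $l\ge\mu$, put $p=4l+4$ and $k_*=9l+9$. If $\Theta\ge\max(\Theta_{k_*},C(l))$ and $|\mathcal F(0)|\le\Theta^{-4p}$, then $\mathcal F$ has a zero $z\in E$ with $\|z\|_l\le1/\Theta$.*

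*Proof.* Set $\theta_0=\Theta^4$, $\theta_{j+1}=\theta_j^{3/2}$, $z_0=0$ and $z_{j+1}=z_j+\mathcal S_{\theta_j}v(z_j)$. We claim that
$$b_j:=1+\|z_j\|_{k_*+\mu}\le\theta_j^{2\mu+2},\qquad|\mathcal F(z_j)|\le\theta_j^{-p}.$$
Given this up to $j$, we have $\|z_{j+1}-z_j\|_l\le C\Theta\theta_j^{l-p}\le\theta_j^{-1}$. So $\|z_{j+1}\|_l\le1/\Theta$. Also $b_{j+1}\le\theta_j^{\mu+1}b_j\le\theta_{j+1}^{2\mu+2}$, and
$$|\mathcal F(z_{j+1})|\le C\Theta^2\theta_j^{3\mu+2-k_*}+C\Theta^3\theta_j^{2\mu-2p}\le\theta_j^{-3p/2}.$$
This proves the claim.

For any other $k$, the same recursion holds for large $j$, so $\|v(z_j)\|_k=O(\theta_j^{2\mu+2})$. Interpolating with $\|v(z_j)\|_0\le\theta_j^{1-p}$ gives convergence in every norm. ∎

Fix an even cutoff $\chi_1$ equal to $1$ on $\pm J$, with compact support $\Sigma\subset\{0<|c|<Q(0)\}$. Call a solution of (2) *regular* if Proposition 3 applies to $U$ and $W=\partial_UN(\varepsilon,U)+G'(U)$.

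**Proposition 5.** *(a) For each $l$ and all small $\varepsilon$, equation (2) has a regular solution with*
$$\operatorname{supp}G\subset\Sigma,\qquad\|U-U^0\|_l\le C_l\varepsilon,\qquad\|G\|_{C^l}\le\varepsilon^l.$$

*(b) Let $(U,G)$ be regular, with $G\in C_c^\infty$. If an odd $G_2$ supported in $[-1,1]$ is close enough to $0$ in $C^\infty$, there is a regular solution $(U+V,\,G+G_2+\chi_1\tilde G)$. Here $(V,\tilde G)$ can be made arbitrarily small in any given norm.*

*Proof.* For a base point $(U_1,G_1)$, let $\mathcal F(V,\tilde G)$ be the left side of (2) at $(U_1+V,\,G_1+\chi_1\tilde G)$, and let $|\cdot|=\|\cdot\|_1$. Proposition 3 and the tame composition estimates give the hypotheses of Lemma 4 with a fixed $\mu$. The base point $(U,G+G_2)$ gives (b).

For (a), put $\Pi'=I-\Pi$ and rewrite (2) with $G=0$ as
$$(1-\Delta)\Pi U+\Pi N=0,\qquad\Pi'U+\varepsilon^2(\partial_t^2+1)^{-1}\Pi'(N-U_{tt}-\Delta U)=0.$$
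At $\varepsilon=0$ this is solved by $U^0$, and the linearization there is triangular and invertible on $X$, by (H). So there is a formal power series solution in $\varepsilon$.

For any $L$, truncation gives $U_1=U^0+O(\varepsilon)$ with residual $O(\varepsilon^L)$ in every norm. At the base point $(U_1,0)$, the constants in Lemma 4 grow like powers of $1/\varepsilon$, with exponents independent of $L$. Take $\Theta$ to be a large power of $1/\varepsilon$, then $L$ large, then $\varepsilon$ small. ∎

Part (a) in Case A proves the smooth assertion of Theorem A, with $g=\varepsilon^2(N+G)$.

**Proof of Theorem B(1).** We use Case B. Suppose $f_0+g_1+\dots+g_i$ has regular solutions at scales $\varepsilon_1\gg\dots\gg\varepsilon_i$, with $\operatorname{supp}g_j\subset\varepsilon_j\Sigma$. The scales are separated so that $g_j$ vanishes on the range of every later breather.

By (a), we can add a breather at a much smaller scale $\varepsilon=\varepsilon_{i+1}$, with $g_{i+1}(u)=\varepsilon^3G(u/\varepsilon)$ arbitrarily close to $0$ in $C^\infty$. Use (b) to repair breathers $i,i-1,\dots,1$ in that order. Repairing breather $j$ changes only $g_j$, so it leaves the later breathers intact.

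All changes at stage $i$ can be made less than $c\,2^{-i}$ in the norms of order $\ell+i$, for any fixed $c>0$. The nonlinearities and each breather therefore converge smoothly. The limit $g$ is a $C^\infty$ limit of functions vanishing near $0$, so it vanishes there to infinite order. ∎

## 5. Analytic nonlinearities

Let $d\in\{1,3\}$ and $\nu=(d-1)/2$. Fix a solution from Proposition 5(a), with $l$ large and $\varepsilon$ small. Constants may now depend on this solution, and auxiliary letters are reused.

The function $u_*(x,t)=U(\varepsilon x/\omega,t)$ solves (1) with $f_*=\omega^{-2}(u+\varepsilon^2(N+G))$. In both remaining assertions, $f_*=f_a+g_*$ with $f_a$ odd and real-analytic and $g_*\in C_c^\infty$. Here $f_a=\omega^{-2}u$ in Case A, and $f_a=f_0(\varepsilon u)/(\varepsilon\omega^2)$ in Case B. So the following result completes Theorems A and B.

**Theorem 6.** *There are odd real-analytic $g$, arbitrarily close to $g_*$ in $C^\ell(\mathbb R)$, such that $f_a+g$ has a real-analytic radial breather of period $2\pi$.*

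Regard radial functions as even functions of $x\in\mathbb R$. With $\xi=x+t$ and $\eta=x-t$, equation (1) becomes
$$\Box(x^\nu u)+x^\nu f(u)=0,\qquad\Box=-4\partial_\xi\partial_\eta.$$
Call a function *symmetric* if it has parity $(-1)^\nu$ in $x$, is even and $\pi$-antiperiodic in $t$, and commutes with complex conjugation. Put
$$q=f_*'(u_*),\qquad\kappa=\frac{3\varepsilon}{4\omega},\qquad[h]_k=\max_{|\alpha|\le k}\sup_{\mathbb R^2}e^{\kappa|x|}|\partial^\alpha h|.$$

### 5.1. Errors with a bounded derivative

**Lemma 7.** *All $[x^\nu u_*]_k$ are finite. For each $\vartheta>0$ and each symmetric $E$ with $[E]_1\le1$, there are entire functions $v$ (symmetric) and $\gamma$ (odd, real on $\mathbb R$) with*
$$[\Box v+qv+x^\nu\gamma(u_*)-E]_0\le\vartheta.$$
*For imaginary parts at most $1$, their derivatives of order at most $3$ are bounded by $C_\vartheta e^{-\kappa|\operatorname{Re}x|}$ and $C_\vartheta$ respectively.*

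*Proof.* Suppose a symmetric, exponentially decaying $v$ solves $(\Box+\omega^{-2})v=F$. Its harmonics satisfy $v_n''+(n^2-\omega^{-2})v_n=-F_n$. Integrate from infinity for $n\ge3$. For $n=1$, use the Green function, which is proportional to $e^{-\varepsilon|x|/\omega}$. This gives $[v]_k\le C_k[F]_{k+2}$. Since $f_*(u_*)-\omega^{-2}u_*=O(u_*^3)$, the first claim follows.

Next mollify $E$, at a scale depending only on $\vartheta$, and apply Proposition 3. Since $q-\omega^{-2}=O(e^{-\varepsilon|x|/\omega})$, the bound just proved gives $[v]_4+\|\gamma\|_{C^4}\le C_\vartheta$. Finally, convolve $v$ and $\gamma$ with sufficiently narrow Gaussians. ∎

### 5.2. Tangencies with light rays

Choose a compact interval $I\subset(0,Q(0))$, independent of $\varepsilon$, such that $(\log Q)''<0$ wherever $Q\ge\min I$. For $c\in I$, consider the curve $\{u_*=c,\ |t|<\pi/2\}$. It has three properties.

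- **(G1)** On it, $\partial_\eta u_*$ vanishes exactly at two points $\pm z(c)$, where $z(c)$ has $x,t>0$. There $\partial_\eta^2u_*<0$. The function $\tau(c)=\xi(z(c))$ satisfies $\tau'=1/\partial_\xi u_*(z(c))<0$.
- **(G2)** Elsewhere on the curve, $|\tau'(c)|\,(|\partial_\xi u_*|-|\partial_\eta u_*|)<1$.
- **(G3)** The set $z(I)$ is a graph $\eta=\eta_*(\xi)$ with $|\eta_*'|<1$. The length of $\tau(I)$ is of order $1/\varepsilon$.

To verify these, let $L=\log U$. In the region concerned, $L=\log Q(y)+\log\cos t+O(\varepsilon)$ in $C^4$, and $L$ is even in both variables. Uniformly in $\varepsilon$, therefore, $L_{yy}$ and $L_{tt}$ are negative and bounded away from $0$, while $L_{yt}=O(\varepsilon|yt|)$.

Differentiate along the tangent vector $(|L_t|,-|L_y|)$ in the first quadrant. We find that $|\partial_xu_*|$ strictly increases from $0$, while $|\partial_tu_*|$ strictly decreases to $0$. They agree at exactly one point $z(c)$. This point is the strict maximum, in that quadrant, of
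$$\min(|\partial_xu_*|,|\partial_tu_*|)=\big||\partial_\xi u_*|-|\partial_\eta u_*|\big|.$$
At $z(c)$ we have $t=O(\varepsilon)$, so $L_{xx}\asymp-\varepsilon^2$, $L_{tt}\asymp-1$ and $L_{xt}=O(\varepsilon^3)$. Hence
$$|L_{xx}-L_{tt}|<-(L_{xx}+L_{tt}-2L_{xt}).$$
This says that $|\partial_\xi\partial_\eta u_*|<-\partial_\eta^2u_*$. Also $\tau(c)=\omega Q^{-1}(c)/\varepsilon+O(1)$. Properties (G1)–(G3) follow.

Fix $\chi\in C_c^\infty(\operatorname{int}I)$ with $0\le\chi\le1$, equal to $1$ on an open interval $I_0$ with $|\tau(I_0)|>2\pi$. Fix a real $\beta\in C_c^\infty(\tau(I_0))$ with
$$\sum_{k\in\mathbb Z}\beta(\cdot-k\pi)=\tfrac12.\tag7$$
Define $b\in C_c^\infty(I_0)$ by
$$b(c)=\beta(\tau(c))\;x^{-\nu}\big(\tfrac12\tau'(c)\,\partial_\eta^2u_*\big)^{1/2}\Big|_{z(c)}.$$

### 5.3. Adapted complex domains

Let $\delta>0$ be small. Extend $u_*$ to the tube $|\operatorname{Im}\xi|,|\operatorname{Im}\eta|<1$ by
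$$\tilde u(z)=\sum_{|\alpha|\le20}\partial^\alpha u_*(\operatorname{Re}z)\,(i\operatorname{Im}z)^\alpha/\alpha!.$$
Let $\mathcal U$ be the set of smooth $u$ on this tube such that $x^\nu u$ is symmetric and
$$(1+|x|)^\nu e^{\kappa|\operatorname{Re}x|}\,|\partial^\alpha(u-\tilde u)|\le\delta^5$$
for all real derivatives of order at most $10$. Constants below are independent of $\delta$ and of $u\in\mathcal U$. The symbols $u_\xi,u_\eta$ denote Wirtinger derivatives.

The implicit function theorem solves $u_\eta=0$ by $\eta=\eta_u(\xi)$ on a fixed complex neighbourhood of $\tau(I)$. Let $\tau_u$ be the inverse of $\xi\mapsto u(\xi,\eta_u(\xi))$. These maps are bounded in $C^9$ and commute with conjugation. Their values are Lipschitz in $u$ for the $C^1$ norm.

Put $\Phi(c)=\chi(\operatorname{Re}c)\operatorname{Im}\tau_u(c)$ for $\operatorname{Re}c\ge0$, and extend $\Phi$ oddly. Define
$$\varphi=\Phi\circ u,\qquad\psi=\big(\operatorname{Im}(u_\xi u_\eta)\big)^2,\qquad\Lambda=\max\big(|\operatorname{Im}\xi|,\ |\operatorname{Im}\eta|,\ |\varphi|+\psi\big).$$
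For $\delta/4\le s\le\delta$, set
$$\Omega_s=\{\Lambda<s\},\qquad D_s=\{c:|\operatorname{Im}c|<C_0s,\ |\Phi(c)|<s\}.$$
Here $C_0$ is fixed so large that $u(\Omega_s)\subset D_s$. The domains are invariant under the symmetries. On $\Omega_s$ and the surrounding tube of width $\delta$,
$$\varphi=A\operatorname{Im}\xi+B\operatorname{Im}\eta+O(\delta^2),\qquad(A,B)=(\chi\tau')(|u_*|)\,(\partial_\xi u_*,\partial_\eta u_*)\big|_{\operatorname{Re}z}.$$
Call a real point a *tangency* if $\partial_\eta u_*=0$ and $\chi(|u_*|)\ge\frac12$ there.

**Lemma 8.** *Let $u\in\mathcal U$ be holomorphic on $\Omega_s$.*

*(a) If $z\in\Omega_s$ and $0\le\theta\le1$, then $\Lambda(\operatorname{Re}z+i\theta\operatorname{Im}z)<s(1+\theta)/2$.*

*(b) The map $\tau_u$ is holomorphic on $D_s\cap\{\operatorname{Re}c\in I_0\}$.*

*(c) For $|\operatorname{Im}\xi|<s$, the slice $\{\eta:(\xi,\eta)\in\Omega_s\}$ meets each vertical line in an interval. It contains a graph $\mathcal C_\xi$ over $\mathbb R$ whose height is $O(\delta)$ in $C^2$. Near each tangency with first coordinate $\operatorname{Re}\xi$, this graph is a straight segment of small fixed length through the nearby zero of $u_\eta(\xi,\cdot)$.*

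*Proof.* (a) Both $\varphi$ and $\psi$ vanish at real points. Taylor's formula bounds the left side by $\theta\Lambda(z)+C(1-\theta)\delta^2$.

(b) By (G3), $|\operatorname{Im}\eta_u(\xi)|\le(1-c_0)|\operatorname{Im}\xi|$ for a fixed $c_0>0$. At $(\xi,\eta_u(\xi))$ we have $\psi=0$ and $|\varphi|\le|\operatorname{Im}\xi|$. So this point lies in $\Omega_s$ when $|\operatorname{Im}\xi|<s$, and the holomorphic implicit function theorem applies.

(c) Write $\eta=\eta_1+i\eta_2$. For the first claim, fix a small $c_1>0$ and distinguish three cases.

- If $|A|+|B|\le\frac34$, the constraint $|\varphi|+\psi<s$ holds for all $|\eta_2|<s$.
- If $|B|\ge c_1$, both functions $\pm\varphi+\psi$ are monotone in $\eta_2$.
- Otherwise $|A|>\frac12$ and $|B|<c_1$, so the real point is close to a symmetric copy of $z(I)$. There $\partial_{\eta_2}^2\varphi=O(\delta)$, while
$$\partial_{\eta_2}^2\psi=2\big(\partial_\eta(\partial_\xi u_*\,\partial_\eta u_*)\big)^2+O(\delta)$$
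is bounded below by a positive constant, by (G1). Both functions $\pm\varphi+\psi$ are therefore convex.

In each case the section is an interval.

Near a tangency, let $\eta_0$ be the zero of $u_\eta$. Consider the segment $\eta=\eta_0+r(1\pm iC_1\delta)$, $|r|\le2r_1$. Along it, $\varphi_r(0)=0$ and
$$\varphi_{rr}=\varphi_{\eta_1\eta_1}\pm2C_1\delta\,\varphi_{\eta_1\eta_2}+O(\delta^2).$$
Here $\varphi_{\eta_1\eta_1}=O(\delta)$, and $\varphi_{\eta_1\eta_2}=\partial_\eta B+O(\delta)$ is bounded away from zero.

Choose $C_1$ large, and choose the sign so that $\delta\le|\varphi_{rr}|\le C\delta$ and $\varphi(0)\varphi_{rr}\le0$. Along the segment we also have $\psi\le C\delta^2r^2$. So for small fixed $r_1$, both $|\varphi|+\psi<s$ and $|\operatorname{Im}\eta|<s$ hold on it.

At distance at least $r_1$ from the tangencies on this line, (G2) and compactness give $|A|-|B|\le1-c_2$ with $c_2>0$. So we can choose $\theta$ with $|\theta|$ and $|A-\theta B|$ uniformly less than $1$. A horizontal segment of fixed length at height $-\theta\operatorname{Im}\xi$ then lies in the slice. Since vertical sections are intervals, a partition of unity joins these local graphs. ∎

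By (c), the slices are simply connected. Suppose $F$ is holomorphic on $\Omega_s$ and decays exponentially on each smaller $\Omega_{s'}$. Then $\int_{-\infty}^\eta F\,d\eta$ and the *radiation*
$$RF(\xi)=\int_{\mathcal C_\xi}F\,d\eta$$
are well defined. They are holomorphic, since a path in a smaller domain also serves for nearby $\xi$. If $F$ is symmetric, $RF$ is $\pi$-antiperiodic and has parity $(-1)^\nu$. The same statements hold with $\xi$ and $\eta$ exchanged.

### 5.4. An approximate inverse with no loss of domain

Write $\|h\|=\sup_{\Omega_s}e^{\kappa|\operatorname{Re}x|}|h|$.

**Proposition 9.** *Fix $\vartheta>0$. Let $\delta$ be sufficiently small, let $\delta/2\le s\le\delta$, and let $u\in\mathcal U$ be holomorphic on $\Omega_s$. Let $h$ be symmetric and holomorphic on $\Omega_s$, with $\|h\|\le1$. Then there are holomorphic functions $v$ on $\Omega_s$ (symmetric) and $\gamma$ on $D_s$ (odd, real on $\mathbb R$) with*
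$$\|\Box v+q(\operatorname{Re}z)v+x^\nu\gamma(u)-h\|\le\vartheta,\qquad\|v\|\le C_\vartheta,\qquad\sup_{D_{s'}}|\gamma|\le\frac{C_\vartheta}{\sqrt{s-s'}}.$$

*Proof.* **Step 1: Abel inversion.** The function $\rho=Rh$ is bounded by $C$ on $|\operatorname{Im}\xi|<s$. Its smooth dyadic Fourier pieces satisfy
$$|\rho_j(\xi)|\le C\exp\big(-2^j(s-|\operatorname{Im}\xi|)/C\big).$$
Fix a large $n_0$. Write $\rho=\rho^\flat+\rho^\sharp$, where $\rho^\flat$ collects the pieces with $2^j<n_0$. Both parts are bounded by $C$, and $|(\rho^\flat)'|\le Cn_0$.

Define $p$ by multiplying the $n$th Fourier coefficient of $\rho^\sharp$ by $(|n|/\pi)^{1/2}e^{-i\pi\operatorname{sgn}(n)/4}$. Let $p_1$ be its antiperiodic primitive. Summing the dyadic bounds and using Fresnel's integral gives
$$|p(\xi)|\le C(s-|\operatorname{Im}\xi|)^{-1/2},\qquad|p_1|\le Cn_0^{-1/2},\qquad\int_{\mathbb R}p(\xi+\zeta^2)\,d\zeta=\rho^\sharp(\xi).\tag8$$
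The last integral is improper.

**Step 2: the change of nonlinearity.** On $D_s$, put $\gamma_0(c)=b(\operatorname{Re}c)\,p(\tau_u(c))$ for $\operatorname{Re}c\ge0$, and extend it oddly. By Lemma 8(b), $|\bar\partial\gamma_0|\le C(s-|\Phi|)^{-1/2}$, with support over $\pm\operatorname{supp}b$.

Let $\gamma_1$ be the Cauchy transform of $1_{D_s}\bar\partial\gamma_0$. Integrating in the coordinate $\tau_u$ gives
$$|\gamma_1|\le C\delta^{1/2}\log(1/\delta)\le\delta^{1/4}.$$
Also $\gamma_1$ is odd and holomorphic in a fixed disc about $0$, so $\|x^\nu\gamma_1(u)\|\le C\delta^{1/4}$. The function $\gamma=\gamma_0-\gamma_1$ is holomorphic on $D_s$.

Put $\iota=n_0^{-1/2}+\delta^{1/4}$. We claim that
$$R(x^\nu\gamma(u))=\rho^\sharp+O(\iota).\tag9$$
It suffices to treat $\gamma_0$. Let $T=\tau_u\circ u$ at positive levels; negative levels follow by symmetry. Off the straight segments of Lemma 8(c), $|T_\eta|$ is bounded below on the support of the integrand. One integration by parts bounds this contribution by $C\sup|p_1|$.

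Take $r_1$ so small that any segment meeting this support stays over $\pm I_0$. On a segment near $z(I)$, write $T=\xi+\zeta(r)^2$, where $\zeta$ has bounded derivatives and
$$\zeta(0)=0,\qquad\zeta'(0)=\big(\tfrac12\tau'\partial_\eta^2u_*\big)^{1/2}+O(\delta).$$
The integral over the segment becomes $\int a(r)\,p(\xi+\zeta^2)\,d\zeta$. By the definition of $b$, we have $a(0)=\beta(\operatorname{Re}\xi)+O(\delta)$.

Since $(a-a(0))/\zeta$ is bounded in $C^1$, integration by parts replaces $a$ by $a(0)$ at cost $C\sup|p_1|$. The region $\{\zeta:|\operatorname{Im}(\xi+\zeta^2)|<s\}$ contains $\mathbb R$, and its vertical sections are intervals. So we may replace the path by $\mathbb R$. The added pieces stay away from $\zeta=0$ and cost the same amount.

By (8), the segment contributes $\beta(\operatorname{Re}\xi)\rho^\sharp(\xi)+O(\iota)$. By symmetry, the boundedly many segments contribute $\beta(\pm\operatorname{Re}\xi-k\pi)\rho^\sharp(\xi)+O(\iota)$ for the relevant signs and integers $k$. Summing with (7) proves (9).

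**Step 3: the free wave equation.** Let $F=h-x^\nu\gamma(u)$, so that $RF=\rho^\flat+O(\iota)$. Define $\tilde\rho$ by dividing the $n$th Fourier coefficient of $RF$ by $1+(-1)^\nu e^{-n^2}$. Only odd $n$ occur, so this operation is the identity plus convolution with a fixed smooth function. Put
$$E=\frac{e^{-x^2}}{2\sqrt\pi}\big(\tilde\rho(\xi)+\tilde\rho(\eta)\big).$$
A Gaussian integral gives $RE=RF$. Separating the contribution of $\rho^\flat$ gives a symmetric $E_1$ on $\mathbb R^2$ with
$$[E_1]_1\le Cn_0,\qquad\|E-E_1(\operatorname{Re}z)\|\le C(\iota+n_0\delta).$$

The function $Z=\int_{-\infty}^\eta(F-E)\,d\eta$ decays at both ends. By the symmetry $\xi\leftrightarrow\eta$, the full integral $\int Z\,d\xi$ has zero $\eta$-derivative. It is antiperiodic, so it vanishes. Hence
$$v=-\tfrac14\int_{-\infty}^\xi Z\,d\xi$$
decays at both ends and solves $\Box v=F-E$. It is symmetric, by uniqueness of decaying solutions.

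Integrating from the nearer end gives $|\nabla v|\le C(s-s')^{-1/2}e^{-\kappa|\operatorname{Re}x|}$ on $\Omega_{s'}$. By Lemma 8(a),
$$\|v-v(\operatorname{Re}z)\|\le C\delta\int_0^1\big((1-\theta)\delta\big)^{-1/2}d\theta\le C\delta^{1/2}.$$

**Step 4: the remaining error.** On $\mathbb R^2$ we have $F-E=F_1-x^\nu\gamma_0(u)$, with $[F_1]_0\le C$. The identity $p(T)=|\nabla T|^{-2}\nabla T\cdot\nabla p_1(T)$ gives
$$x^\nu\gamma_0(u)=\partial_\xi Y_1+\partial_\eta Y_2+Y_0,$$
where $|Y_i|\le Cn_0^{-1/2}$ and each $Y_i$ is supported in $|x|\le C$.

For $x\ge-1$, insert this decomposition into $v=-\frac14\int_\xi^\infty\!\int_\eta^\infty(F-E)$. For $x\le1$, use the opposite quadrant. Patching and symmetrizing gives $v=v_1+v_2$ on $\mathbb R^2$, with $[v_1]_1\le C$ and $[v_2]_0\le Cn_0^{-1/2}$.

Therefore $\|v\|\le C$ and, in the norm $\|\cdot\|$,
$$\Box v+q(\operatorname{Re}z)v+x^\nu\gamma(u)-h=(qv_1-E_1)(\operatorname{Re}z)+O(\iota+n_0\delta).$$
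Fix $n_0$ so that the term of order $n_0^{-1/2}$ is at most $\vartheta/4$. Now $[qv_1-E_1]_1\le Cn_0$, independently of $\delta$. Lemma 7 supplies entire corrections to $v$ and $\gamma$ that cancel this term on $\mathbb R^2$ to accuracy $\vartheta/4$. Passing from $\operatorname{Re}z$ to $z$, and from $u_*$ to $u$, costs $C_\vartheta\delta$. Taking $\delta$ small finishes the proof. ∎

### 5.5. Proof of Theorem 6

Set $M=\ell+30$ and $\vartheta=2^{-M-1}$. Put
$$\sigma_j=2^{-j-2}\delta,\qquad s_0=\delta,\qquad s_{j+1}=s_j-\sigma_j,$$
so that $s_j\downarrow\delta/2$. We construct $u_j\in\mathcal U$ holomorphic on $\Omega_{s_j}(u_j)$, and odd $g_j$ holomorphic on $D_{s_j}(u_j)$ and real on $\mathbb R$. They will satisfy $\|g_j-g_0\|_{C^2}\le\delta$ and
$$e_j:=\big\|\Box(x^\nu u_j)+x^\nu(f_a+g_j)(u_j)\big\|\le\sigma_j^M.$$

**Start.** Convolve $u_*$ and $g_*$ at scale $\delta$ with an even kernel of the form Gaussian times polynomial. Choose it with integral $1$ and vanishing moments of orders $1,\dots,M+1$. The results $u_0,g_0$ are entire.

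Their derivatives are bounded independently of $\delta$ on tubes of width $O(\delta)$, with the weight of $\mathcal U$ in the case of $u_0$. At real points they differ from $u_*,g_*$ by $O(\delta^{M+1})$, with all derivatives. Taylor's formula in the imaginary directions gives $e_0=O(\delta^{M+1})\le\sigma_0^M$. Joining $u_0$ to $\tilde u$ by a symmetric cutoff at imaginary distance between $2\delta$ and $3\delta$ puts it within $\delta^6$ of $\tilde u$, in the norm defining $\mathcal U$.

**Inductive step.** Apply Proposition 9, rescaled by $e_j$, to minus the residual. This gives $v$ and $\gamma$. The function $V=v/x^\nu$ is holomorphic, by parity.

Since $\Lambda$ is uniformly Lipschitz, there is a cutoff $\zeta_j$, invariant under the symmetries, with the following properties. It equals $1$ on $\Omega_{s_j-\sigma_j/2}$, is supported in $\Omega_{s_j-\sigma_j/4}$, and has $k$th derivatives $O(\sigma_j^{-k})$. Put
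$$u_{j+1}=u_j+\zeta_jV,\qquad g_{j+1}=g_j+\gamma.$$

By Cauchy's estimates, the change in $u_j$ is $O(\sigma_j^{M-11})$ in the norm defining $\mathcal U$. Also $\gamma^{(k)}=O(\sigma_j^{M-k-1})$ on $D_{s_j-\sigma_j/4}$. These bounds are summable, so $u_{j+1}\in\mathcal U$ and $\|g_{j+1}-g_0\|_{C^2}\le\delta$. Moreover $\Lambda$ and $\Phi$ change by $O(\sigma_j^2)$. Hence
$$\Omega_{s_{j+1}}(u_{j+1})\subset\Omega_{s_j-\sigma_j/2}(u_j),\qquad D_{s_{j+1}}(u_{j+1})\subset D_{s_j-\sigma_j/2}(u_j).$$
So $u_{j+1}$ and $g_{j+1}$ are holomorphic where required.

On the new domain, the segment from $u_j(z)$ to $u_{j+1}(z)$ lies in $D_{s_j-\sigma_j/4}(u_j)$. Also $(f_a+g_j)'(u_j)=q(\operatorname{Re}z)+O(\delta)$. For small $\delta$, Taylor's formula therefore gives
$$e_{j+1}\le(\vartheta+C_\vartheta\delta)e_j+C_\vartheta\sigma_j^{-4}e_j^2\le2^{-M}e_j\le\sigma_{j+1}^M.$$

**Limit.** All the domains $\Omega_{s_j}(u_j)$ contain a common tube about $\mathbb R^2$, and all the $D_{s_j}(u_j)$ contain a common strip about $\mathbb R$. On these, $u_j$ and $g_j$ converge uniformly to holomorphic functions $u$ and $g$. They satisfy
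$$\Box(x^\nu u)+x^\nu(f_a+g)(u)=0,\qquad\|g-g_*\|_{C^\ell(\mathbb R)}=O(\delta).$$

Since $u$ is even in $x$, it defines a real-analytic radial solution on $\mathbb R^d\times\mathbb R$. It decays exponentially with its derivatives. It is $\pi$-antiperiodic in $t$ and close to $u_*\ne0$, so it is not constant in time. This proves Theorem 6, and with it Theorems A and B. ∎
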